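\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{guess}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega_0}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cL}{c_{\rm LR}}
\newcommand{\cH}{c_{\rm HZ}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}\ }

\begin{document}
\title{Disjunction energy of convex sets\\ and coisotropic Hofer-Zehnder capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a representation formula for the Hofer energy needed to disjoin a compact convex set from a closed convex set in $\R^{2n}$. If the second set is a coisotropic subspace, the energy is the minimal action of a leafwise chord, which Jin and Lu identified with the coisotropic Hofer-Zehnder capacity. If the two sets coincide, we find that displacement energy and Hofer-Zehnder capacity agree on convex bodies in every dimension. We also construct optimal relative embeddings into cylinders after one stabilization, and bound the cylindrical capacity of every convex body by an absolute constant times its Hofer-Zehnder capacity.
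\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Coisotropic capacities and disjunction energy}

On $\R^{2n}$ let $J(q,p)=(-p,q)$, $\om(u,v)=\langle Ju,v\rangle$ and $X_H=J\nabla H$. For $0\le k<n$ put
$$
\R^{n,k}=\{p_{k+1}=\dots=p_n=0\},\qquad
V_0^{n,k}=(\R^{n,k})^{\om}={\rm span}(\partial_{q_{k+1}},\dots,\partial_{q_n}).
$$
The leaves of the coisotropic subspace $\R^{n,k}$ are translates of $V_0^{n,k}$. Let $B^{2n}(r)$ be the open ball and
$$
W^{2n}(r)=\{q_n^2+p_n^2<r^2\ \hbox{ or }\ p_n<0\}.
$$

Consider symplectic manifolds $M$ with coisotropic submanifolds $N$, always with the leaf relation. A \textsf{relative embedding} $(M_0,N_0)\to(M_1,N_1)$ will mean an equidimensional symplectic embedding $\psi$ such that $\psi^{-1}(N_1)=N_0$ and points on different leaves are sent to different leaves. A \textsf{coisotropic capacity} in the sense of Lisi and Rieser \cite{LR} is an invariant $c$ of such pairs which is monotone under relative embeddings, scales linearly with the symplectic form, and satisfies
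$$
c(B^{2n}(r),\R^{n,k})=c(W^{2n}(r),\R^{n,k})=\pi r^2/2 .
$$
Here, for open $D\subset\R^{2n}$, the pair $(D,D\cap\R^{n,k})$ is written $(D,\R^{n,k})$.

The \textsf{coisotropic Hofer-Zehnder capacity} $\cL$ is defined like the Hofer-Zehnder capacity $\cH$, with fast periodic orbits replaced by nonconstant orbits that start on $N$ and return to the same leaf within time one. It is a coisotropic capacity by \cite[Theorem~1.14]{LR}. The axioms imply
\begin{equation}\label{e:cW}
c(D,\R^{n,k})\le c_W(D,\R^{n,k}):=\inf\{\pi r^2/2\mid (D,\R^{n,k})\hbox{ embeds relatively in }(W^{2n}(r),\R^{n,k})\}
\end{equation}
for every coisotropic capacity $c$. The absolute counterpart of $c_W$ is the \textsf{cylindrical capacity} $c_Z(D)$, the infimum of the numbers $\pi r^2$ such that $D$ embeds symplectically in $\R^{2n-2}\times B^2(r)$.

For a Hamiltonian $H$ on $[0,1]\times\R^{2n}$ with flow $\phi_H^t$, let $\|H\|=\int_0^1(\sup H_t-\inf H_t)\,dt$.

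\begin{definition}
The \textsf{disjunction energy} of a compact set $X$ and a closed set $Y$ is
$$
e(X,Y)=\inf\{\|H\|\mid H\hbox{ has compact support and }\phi^1_H(X)\cap Y=\emptyset\}.
$$
The number $e(X)=e(X,X)$ is Hofer's \textsf{displacement energy} \cite{Ho90}.
\end{definition}

\subsection{Background and main results}

The action of an absolutely continuous curve $x$ is $A(x)=\frac12\int\om(x,\dot x)\,dt$. Such a curve in a compact convex set $X$ will be called a \textsf{characteristic arc of $X$} if, for almost every $t$,
\begin{equation}\label{e:arc}
\om(z-x(t),\dot x(t))\le0\qquad\forall z\in X .
\end{equation}
This says that $-J\dot x$ lies in the normal cone of $X$. So the arc is either constant or a generalized characteristic on $\partial X$. A nonconstant characteristic arc with both ends on one leaf of $\R^{n,k}$ is a \textsf{generalized leafwise chord}. The main theorem of Jin and Lu is the following.

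\begin{theorem}[{\cite[Theorem~1.5]{JL}}]\label{th:JL}
If a bounded convex domain $D\subset\R^{2n}$ meets $\R^{n,k}$, then $\cL(D,\R^{n,k})$ is the least positive action of a generalized leafwise chord on $\partial D$, and this least action is attained.
\end{theorem}

A chord attaining it is called a \textsf{carrier}. The corresponding formula for $\cH(D)$ and closed characteristics is due to Hofer and Zehnder \cite{HZ90}.

Capacities of Hofer-Zehnder type bound Hofer energies from below. The inequality $\cH\le e$ is Hofer's \cite{Ho93}, and Lagrangian versions appear in \cite{BM,HLS,LR25}. Upper bounds for the energy of convex sets have been harder to obtain. Abbondandolo, Edtmair and Kang \cite{AEK}, building on \cite{Ed}, proved $c_Z=e=\cH$ for convex bodies in $\R^4$ by means of global surfaces of section. In higher dimensions Gluskin and Ostrover \cite{GO} proved $e\le c_Z\le4\cH$ for centrally symmetric convex bodies. For general convex bodies, the earlier bounds known to us for $e/\cH$ and $c_Z/\cH$ grow with the dimension. The Gromov width can be strictly smaller than $\cH$, by the example of Haim-Kislev and Ostrover \cite{HKO}.

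We strengthen Theorem~\ref{th:JL} in two ways. The minimal action is shown to equal the disjunction energy, and the subspace $\R^{n,k}$ is replaced by an arbitrary proper closed convex set.

\medskip
\noindent 1.2.1. {\bf A representation formula for the disjunction energy}.\;
Let $\mathcal P$ be the space of Lipschitz paths $x:[0,1]\to\R^{2n}$ with $x(0)=0$. For a nonempty set $X\subset\R^{2n}$ define
$$
\sigma_X(v)=\sup_{z\in X}\om(z,v),\qquad L_X(x)=\int_0^1\sigma_X(\dot x)\,dt\in(-\infty,+\infty].
$$
Thus $\sigma_X(v)=h_X(-Jv)$, where $h_X$ is the support function. For intersecting sets $D$ and $C$ put
\begin{equation}\label{e:b}
\bb(D,C)=\inf\left\{\frac{(L_D(x)+L_C(y))^2}{4(A(x)+A(y))}\ \bigg|\ x,y\in\mathcal P,\ x(1)+y(1)=0,\ A(x)+A(y)>0\right\}.
\end{equation}

\begin{theorem}\label{th:main}
Let $D\subset\R^{2n}$ be compact and convex, and let $C\ne\R^{2n}$ be a closed convex set which meets $D$. Then
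$$
e(D,C)=\bb(D,C).
$$
\end{theorem}

Neither set has to be smooth or symmetric, or to have interior points. The main new ingredient is the inequality $e\le\bb$. We prove it with an explicit product of shears, one for each edge of a polygon. The opposite inequality is reduced to the results of \cite{JL,LR} by a folding construction.

\begin{corollary}\label{cor:main}
Let $D\subset\R^{2n}$ be a bounded convex domain.
\begin{enumerate}
\item[\rm(i)] If $D$ meets $\R^{n,k}$, then
$$
e(\overline D,\R^{n,k})=\cL(D,\R^{n,k})=\min\{A(x)>0\mid x\hbox{ is a generalized leafwise chord on }\partial D\}.
$$
\item[\rm(ii)] $e(\overline D)=\cH(D)$.
\end{enumerate}
\end{corollary}

So Hofer's energy-capacity inequality is an equality on all convex bodies, and every invariant between $\cH$ and $e$ equals the minimal action there.

For two convex bodies the energy is again an action. A \textsf{characteristic bigon} of $(D,C)$ is a closed curve made of a characteristic arc of $D$ followed by a characteristic arc of $C$. One of the two arcs may be constant.

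\begin{corollary}\label{cor:bigon}
If the interiors of two convex bodies $D,C\subset\R^{2n}$ meet, then
$$
e(D,C)=\min\{A(\gamma)>0\mid\gamma\hbox{ is a characteristic bigon of }(D,C)\}.
$$
\end{corollary}

The next inequality contains the case $p=1$ of the Brunn-Minkowski type inequalities of \cite{AAO} and \cite{JL}.

\begin{corollary}\label{cor:BM}
If $(D_1,C_1)$ and $(D_2,C_2)$ are pairs as in Theorem~\ref{th:main}, then
$$
e(D_1+D_2,\overline{C_1+C_2})^{1/2}\ge e(D_1,C_1)^{1/2}+e(D_2,C_2)^{1/2}.
$$
\end{corollary}

\medskip
\noindent 1.2.2. {\bf Embeddings into cylinders}.\;
By (\ref{e:cW}), the strongest possible upper bound would be $c_W=\cL$, because it would apply to all coisotropic capacities at once. We obtain it when one leaf direction is not used by a carrier. This can always be arranged by one stabilization.

\begin{theorem}\label{th:cyl}
Let $D\subset\R^{2n}$ be a bounded convex domain which meets $\R^{n,k}$.
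\begin{enumerate}
\item[\rm(i)] If $k\le n-2$ and some carrier lies in a hyperplane containing $\R^{n,k}$, then $c_W(D,\R^{n,k})=\cL(D,\R^{n,k})$.
\item[\rm(ii)] For every $0\le k<n$ and every $R$ with $\pi R^2/2\ge\cL(D,\R^{n,k})$,
$$
c_W(D\times B^2(R),\R^{n+1,k})=\cL(D,\R^{n,k}).
$$
\end{enumerate}
\end{theorem}

Without stabilization we lose only an absolute constant in the absolute and Lagrangian cases. Part (i) below removes the central symmetry from \cite[Theorem~1.4]{GO}, with a larger constant.

\begin{theorem}\label{th:const}
Let $D\subset\R^{2n}$ be a bounded convex domain.
\begin{enumerate}
\item[\rm(i)] If $n\ge2$, then $c_Z(D)\le63\,\cH(D)$.
\item[\rm(ii)] If $n\ge3$ and $D$ meets $\R^{n,0}$, then $c_W(D,\R^{n,0})\le\frac{63}2\,\cL(D,\R^{n,0})$.
\end{enumerate}
\end{theorem}

We do not prove that these constants can be replaced by $1$; see Section~\ref{sec:conj}.

\begin{remark}
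Several devices used below come from earlier work. Polygons and reorderings of their edges in the dual action principle are central to Haim-Kislev's formula for polytopes \cite{HK}. Conjugation and commutator estimates for the Hofer norm go back to Sikorav; see \cite[Chapter~5]{HZ94}. Discarding the part of a Hamiltonian that is irrelevant to a given set is close in spirit to Usher's observations \cite{Us}. The conversion of energy into an embedding is the folding of Lalonde and McDuff \cite{LM}. Multiple folding was developed by Schlenk \cite{Sch}; see also \cite{Gu}.
\end{remark}

\noindent{\bf Outline of the paper}.
Section~\ref{sec:prep} collects properties of the Hofer norm and of $\bb$. Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, where Lemma~\ref{lem:shear} is the key step. The corollaries and Theorem~\ref{th:cyl} are proved in Section~\ref{sec:cor}, and Theorem~\ref{th:const} in Section~\ref{sec:const}. Section~\ref{sec:conj} states what remains open.

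\section{The Hofer norm, the dual functional and preparations}\label{sec:prep}

Let $\mathcal G$ be the group of time-one maps of smooth Hamiltonians on $\R^{2n}$ whose flows consist of globally defined diffeomorphisms. No support condition is imposed. For $\psi\in\mathcal G$ let $\|\psi\|\in[0,\infty]$ be the infimum of $\|H\|$ over such Hamiltonians with $\phi_H^1=\psi$. The usual composition formulas give
$$
\|\psi^{-1}\|=\|\psi\|,\qquad\|\psi\psi'\|\le\|\psi\|+\|\psi'\|,\qquad\|g\psi g^{-1}\|=\|\psi\|
$$
for every symplectomorphism $g$ of $\R^{2n}$.

\begin{lemma}\label{lem:cut}
If $X$ is compact, $Y$ is closed and $\psi\in\mathcal G$ satisfies $\psi(X)\cap Y=\emptyset$, then $e(X,Y)\le\|\psi\|$.
\end{lemma}

\begin{proof}
Let $\psi=\phi_H^1$. Choose a compactly supported $\chi$ with $0\le\chi\le1$ which equals $1$ near $\bigcup_t\phi_H^t(X)$. The Hamiltonian $\chi\cdot(H_t-H_t(0))$ moves $X$ in the same way as $H$. Its oscillation is no larger, because the range of $H_t-H_t(0)$ is an interval containing $0$.
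\end{proof}

The quantities $A$ and $L_X$ are unchanged by increasing reparametrizations, so rectifiable curves may be taken Lipschitz. The concatenation $x_1*\dots*x_M$ of paths in $\mathcal P$ is formed by translating each path to the endpoint of its predecessor. Then $L_X$ is additive, and
\begin{equation}\label{e:concat}
A(x_1*\dots*x_M)=\sum_iA(x_i)+\frac12\sum_{i<l}\om(x_i(1),x_l(1)).
\end{equation}
A \textsf{polygon} with edges $v_1,\dots,v_m$ is the concatenation of the segments $t\mapsto tv_j$. Since $\sigma_X$ is a supremum of linear functions, replacing a piece of a path by its chord does not increase $L_X$. The actions of inscribed polygons converge to the action of the path as the mesh tends to zero. Hence the infimum in (\ref{e:b}) may be taken over polygons.

Both $e(D,C)$ and $\bb(D,C)$ are invariant under an affine symplectic map applied to both sets. We may therefore assume $0\in D\cap C$, and then $L_D,L_C\ge0$.

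We use two known dual formulas. Let $D$ be a bounded convex domain containing $0$. By \cite[Proposition~5.1]{JL},
\begin{equation}\label{e:dual}
\cL(D,\R^{n,k})^{1/2}=\min\frac12\int_0^1h_D(-J\dot x)\,dt,
\end{equation}
where $x\in W^{1,2}([0,1],\R^{2n})$ is subject to $x(0)\in\R^{n,k}$, $x(1)-x(0)\in V_0^{n,k}$, $\int_0^1x\,dt\in JV_0^{n,k}$ and $A(x)=1$. The same expression, minimized over closed curves of action $1$, equals $\cH(D)^{1/2}$. This is Clarke's dual principle; see \cite[Proposition~2.1]{AAO}.

\begin{lemma}\label{lem:b}
\begin{enumerate}
\item[\rm(i)] If $X$ is compact, convex and meets $\R^{n,k}$, then
$$
\bb(X,\R^{n,k})=\inf\{L_X(x)^2/(4A(x))\mid x\in\mathcal P,\ x(1)\in V_0^{n,k},\ A(x)>0\}.
$$
\item[\rm(ii)] If $D$ is a bounded convex domain, then $\bb(\overline D,\overline D)=\cH(D)$. If $D$ meets $\R^{n,k}$, then $\bb(\overline D,\R^{n,k})=\cL(D,\R^{n,k})$.
\item[\rm(iii)] For $X$ as in {\rm(i)}, $\bb(X\times\overline{B^2(R)},\R^{n+1,k})=\min\{\bb(X,\R^{n,k}),\pi R^2/2\}$.
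\item[\rm(iv)] Let $\Delta$ be the diagonal in $(\R^{2n}\times\R^{2n},\om\oplus-\om)$. For intersecting compact convex sets $D$ and $C$ we have $\bb(D\times C,\Delta)=\bb(D,C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\sigma_{\R^{n,k}}$ is $0$ on $V_0^{n,k}$ and $+\infty$ elsewhere. So only paths $y$ in the isotropic space $V_0^{n,k}$ matter in (\ref{e:b}), and they have zero length and zero action.

(ii) By (\ref{e:concat}), the loop $x*y$ has action $A(x)+A(y)$. This and Clarke's principle give the first claim. If $x(1)-x(0)\in V_0^{n,k}$, translating $x$ by a vector of $\R^{n,k}$ changes neither $A$ nor $L_D$. Since $\R^{2n}=\R^{n,k}\oplus JV_0^{n,k}$, the condition on $\int x\,dt$ in (\ref{e:dual}) can be replaced by $x(0)=0$. Now use (i) and scaling.

(iii) Assume $0\in X$. Put $b_1=\bb(X,\R^{n,k})$ and $b_2=\bb(\overline{B^2(R)},\R^{1,0})$. By (ii) and the normalization of $\cL$ we have $b_2=\pi R^2/2$. A path in the product has action $A_1+A_2$ and length $L_1+L_2$, where $L_i\ge0$ and $4b_iA_i\le L_i^2$. Hence $4\min(b_1,b_2)(A_1+A_2)\le(L_1+L_2)^2$. Paths with one component equal to zero give the reverse inequality.

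(iv) The pair $(\R^{4n},\Delta)$ is linearly symplectomorphic to $(\R^{4n},\R^{2n,0})$, so (i) applies. Let $(x,u)$ be a path from $0$ to $\Delta$, and set $y(t)=u(1-t)-u(1)$. Then $x(1)+y(1)=0$. The action of $(x,u)$ is $A(x)-A(u)=A(x)+A(y)$, and its length is $L_D(x)+L_C(y)$. Every pair $(x,y)$ in (\ref{e:b}) arises in this way.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

\subsection{Proof of the inequality $e(D,C)\le\bb(D,C)$}

Suppose that $X$ has been moved into a half-space. The following lemma moves it into a second half-space. The shear which does this has infinite Hofer norm, but its unbounded part fixes $X$ and can be absorbed in a conjugation.

\begin{lemma}\label{lem:shear}
Let $X\subset\R^{2n}$ be nonempty. Let $v,\xi\in\R^{2n}$ satisfy $h:=\sigma_X(v)<\infty$ and $\tau:=\om(v,\xi)\ne0$. For all $\psi\in\mathcal G$, $s\ge0$ and $\varepsilon>0$ there is $\psi'\in\mathcal G$ such that
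$$
\sigma_{\psi'(X)}(\xi+v)\le\sigma_{\psi(X)}(\xi)+h-s,\qquad
\|\psi'\|\le\|\psi\|+\frac{s^2}{2|\tau|}+\varepsilon .
$$
\end{lemma}

\begin{proof}
For a smooth function $g:\R\to\R$ define
$$
S_g(z)=z-\tau^{-1}g(\om(z,v))\,v .
$$
This is the time-one map of the Hamiltonian $-\tau^{-1}G(\om(z,v))$, where $G'=g$. Its flow preserves $\om(z,v)$. Therefore $S_g\in\mathcal G$, $S_{g_1}S_{g_2}=S_{g_1+g_2}$ and $\|S_g\|\le|\tau|^{-1}\int_\R|g|$.

Fix $\delta>0$ and a smooth function $g$ with
$$
(t-h+s)_+\le g(t)\le(t-h+s+\delta)_+ .
$$
For every $z\in\R^{2n}$,
\begin{equation}\label{e:shear}
\om(S_gz,\xi+v)=\om(z,\xi)+\om(z,v)-g(\om(z,v))\le\om(z,\xi)+h-s .
\end{equation}
Write $g=g_1+g_2$ with smooth $g_i\ge0$, where $g_1=0$ on $[h+\delta,\infty)$ and $g_2=0$ on $(-\infty,h]$. Then $\|S_{g_1}\|\le(s+2\delta)^2/(2|\tau|)$, and $S_{g_2}$ is the identity on $X$. Put
$$
\psi'=S_{g_1}\circ\big(S_{g_2}\,\psi\,S_{g_2}^{-1}\big).
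$$
We have $\psi'(X)=S_g(\psi(X))$, so (\ref{e:shear}) gives the first inequality. The second follows for small $\delta$ from $\|\psi'\|\le\|S_{g_1}\|+\|\psi\|$.
\end{proof}

For a polygon $x$ with edges $v_1,\dots,v_m$ put
$$
\tau_j=\om(v_j,v_1+\dots+v_{j-1})\quad(2\le j\le m),\qquad\Omega(x)=\sum_{j=2}^m|\tau_j| .
$$
By (\ref{e:concat}), $2A(x)=-\sum\tau_j\le\Omega(x)$. Call $x$ \textsf{nondegenerate} if no $\tau_j$ vanishes.

\begin{lemma}\label{lem:poly}
Let $x$ be a nondegenerate polygon with $L_X(x)<\infty$. For all $\lambda,\varepsilon>0$ there is $\psi\in\mathcal G$ with
$$
\sigma_{\psi(X)}(x(1))\le L_X(x)-\lambda\,\Omega(x),\qquad\|\psi\|\le\tfrac12\lambda^2\Omega(x)+\varepsilon .
$$
\end{lemma}

\begin{proof}
Start with $\psi={\rm id}$. For $j=2,\dots,m$ apply Lemma~\ref{lem:shear} with $\xi=v_1+\dots+v_{j-1}$, $v=v_j$, $s=\lambda|\tau_j|$ and error $\varepsilon/m$. The set $X$ is the same at every step.
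\end{proof}

\begin{prop}\label{prop:upper}
Under the assumptions of Theorem~\ref{th:main}, $e(D,C)\le\bb(D,C)$.
\end{prop}

\begin{proof}
Assume $0\in D\cap C$, and let $a>\bb(D,C)$. Choose polygons $x$ and $y$ with $x(1)+y(1)=0$ such that
\begin{equation}\label{e:choice}
A:=A(x)+A(y)>0,\qquad L:=L_D(x)+L_C(y)<\infty,\qquad L^2/(4A)<a .
\end{equation}

\step1\textsf{We may assume that $x$ and $y$ are nondegenerate.}
Let $w_1,\dots,w_r$ be the edges of $y$. Suppose that some $w_j$ with $j\ge2$ is $\om$-orthogonal to all earlier edges. Delete it and replace $w_1$ by $w_1+w_j$. This preserves $y(1)$ and $A(y)$ and does not increase $L_C(y)$. After finitely many such moves no such edge remains.

If only the edge $w_1=0$ is left, replace it by a short nonzero vector on which $\sigma_C$ is finite. Such vectors exist because $C$ lies in a half-space.

Next multiply the edges of $y$ by generic factors close to $1$. Each $\tau_j$ is a nonzero polynomial in these factors, so $y$ becomes nondegenerate. Moreover $y(1)\ne0$, since $\om(w_r,y(1))\ne0$ when $r\ge2$.

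Finally let $\xi_1,\dots,\xi_m$ be the vertices of $x$ after the origin. Move $\xi_m$ to the new point $-y(1)\neq0$. Perturb the other vertices so that $\om(\xi_j,\xi_{j-1})\ne0$ for $2\le j\le m$. Then $x$ is nondegenerate. Since $\sigma_D$ is continuous and $\sigma_C$ is positively homogeneous, (\ref{e:choice}) survives if all these changes are small.

\step2\textsf{The disjunction.}
Put $\Omega=\Omega(x)+\Omega(y)\ge2A$. Since $L^2/(2\Omega)<a$, we can choose $\lambda>L/\Omega$ with $\lambda^2\Omega/2<a$. Lemma~\ref{lem:poly} gives $\psi_D,\psi_C\in\mathcal G$ with $\|\psi_D\|+\|\psi_C\|<a$ and
\begin{align*}
\om(z,x(1))&\le L_D(x)-\lambda\,\Omega(x)\qquad\forall z\in\psi_D(D),\\
\om(z,y(1))&\le L_C(y)-\lambda\,\Omega(y)\qquad\forall z\in\psi_C(C).
\end{align*}
At a common point of $\psi_D(D)$ and $\psi_C(C)$, the sum of these inequalities would read $0\le L-\lambda\Omega$, which is false. Thus $\psi_C^{-1}\psi_D(D)\cap C=\emptyset$. By Lemma~\ref{lem:cut}, $e(D,C)<a$.
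\end{proof}

\subsection{A relative folding construction}

Let $k\le n-2$. Write the points of $\R^{2n}=\R^{2n-2}\times\R^2$ as $(z,q,p)$, where $(q,p)=(q_n,p_n)$. Then $\R^{n,k}=\R^{n-1,k}\times\{p=0\}$.

\begin{prop}\label{prop:fold}
Let $D$ be a bounded convex domain which meets $\R^{n,k}$, and let
$$
D'=\{z\mid(z,q,0)\in\overline D\hbox{ for some }q\}.
$$
Then $c_W(D,\R^{n,k})\le e(D',\R^{n-1,k})$.
\end{prop}

\begin{proof}
Let $H$ be a compactly supported Hamiltonian on $\R^{2n-2}$ with $\phi_H^1(D')\cap\R^{n-1,k}=\emptyset$, and let $a>\|H\|$. Choose $R$ with $|q|<R$ on $\overline D$. By compactness there is $\delta>0$ such that $\rho_1:=2R\delta+\|H\|<a$ and
\begin{equation}\label{e:delta}
(z,q,\delta)\in\overline D\quad\Longrightarrow\quad\phi_H^1(z)\notin\R^{n-1,k}.
\end{equation}

\step1\textsf{Lifting.}
Let $\chi$ be a smooth nondecreasing function which is $0$ near $(-\infty,0]$ and $1$ near $[\delta,\infty)$. Let $\Phi$ be the time-one map of $\chi(p)H_t(z)$. The equations of motion are
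$$
\dot z=\chi(p)X_{H_t}(z),\qquad\dot q=-\chi'(p)H_t(z),\qquad\dot p=0 .
$$
Hence $\Phi$ is the identity on $\{p=0\}$ and equals $\phi_H^1\times{\rm id}$ on $\{p=\delta\}$. Put $m_+=\int_0^1\max H_t\,dt$ and $w(p)=2R+\|H\|\chi'(p)$. The equation for $q$ gives
$$
\Phi(D)\subset\R^{2n-2}\times T,\qquad T=\{(q,p)\mid0<q+R+m_+\chi'(p)<w(p)\}.
$$

\step2\textsf{Bending.}
The functions
$$
s=\frac{q+R+m_+\chi'(p)}{w(p)},\qquad\rho=\int_0^pw(p')\,dp'
$$
identify $T$ with $(0,1)\times\R$, and $ds\wedge d\rho=dq\wedge dp$. The levels $p=0$ and $p=\delta$ become $\rho=0$ and $\rho=\rho_1$. Choose a smooth $\theta:\R\to(-\pi/2,3\pi/2)$ with $\theta'>0$ and $\theta(\rho)=\pi\rho/\rho_1$ on $[0,\rho_1]$. Define
$$
f:T\to\R^2,\qquad f=\sqrt{2s/\theta'(\rho)}\,\big(\cos\theta(\rho),\sin\theta(\rho)\big).
$$
This map is injective. It is symplectic because $d(s/\theta')\wedge d\theta=ds\wedge d\rho$. It sends $T\cap\{0\le p\le\delta\}$ into $B^2(r)$, where $\pi r^2/2=a$, and the rest of $T$ into the open lower half-plane. Its value lies on the horizontal axis exactly when $p\in\{0,\delta\}$.

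\step3\textsf{The embedding.}
The map $\Psi=({\rm id}\times f)\circ\Phi$ embeds $D$ symplectically in $W^{2n}(r)$. If $\Psi(z,q,p)\in\R^{n,k}$, then $p\in\{0,\delta\}$, and (\ref{e:delta}) excludes $p=\delta$. Since $\Psi(z,q,0)=(z,f(q,0))$, we get $\Psi^{-1}(\R^{n,k})=D\cap\R^{n,k}$.

The same formula shows that two points whose images lie on one leaf differ by a vector of $V_0^{n,k}$. By convexity they lie on one leaf of $D\cap\R^{n,k}$. So $\Psi$ is a relative embedding, and $c_W(D,\R^{n,k})\le a$.
\end{proof}

\subsection{Proof of the inequality $e(D,C)\ge\bb(D,C)$}

\step1\textsf{A convex body $K\subset\R^{2m}$ with $0$ in its interior, and the subspace $\R^{m,0}$.}
Apply Proposition~\ref{prop:fold} to the domain $({\rm int}\,K)\times B^2(R)$, for which the set $D'$ is $K$. With Lemma~\ref{lem:b}(ii),(iii) and (\ref{e:cW}) we obtain
$$
\min\{\bb(K,\R^{m,0}),\pi R^2/2\}=\cL(({\rm int}\,K)\times B^2(R),\R^{m+1,0})\le e(K,\R^{m,0}).
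$$
Letting $R\to\infty$ gives $\bb(K,\R^{m,0})\le e(K,\R^{m,0})$.

\step2\textsf{Two convex bodies $D$ and $C$ with $0$ in their interiors.}
If $\phi_H^1(D)\cap C=\emptyset$, then $\phi_H^1\times{\rm id}$ moves $D\times C$ off $\Delta$. It is generated by a Hamiltonian with the same oscillation as $H$. Lemma~\ref{lem:b}(iv), Step 1 and Lemma~\ref{lem:cut} give
$$
\bb(D,C)=\bb(D\times C,\Delta)\le e(D\times C,\Delta)\le e(D,C).
$$

\step3\textsf{The general case.}
Assume $0\in D\cap C$. Let $H$ have compact support and satisfy $\phi_H^1(D)\cap C=\emptyset$. For small $\varepsilon\in(0,1)$, the closed $\varepsilon$-neighbourhoods $D_\varepsilon$ and $C_\varepsilon$ are still disjoined by $\phi_H^1$. For integers $R\ge1$ let $C_\varepsilon^R=C_\varepsilon\cap\overline{B^{2n}(R)}$. By Step 2 and scaling there are $x_R,y_R\in\mathcal P$ with
$$
x_R(1)+y_R(1)=0,\qquad A(x_R)+A(y_R)=1,\qquad L_{D_\varepsilon}(x_R)+L_{C^R_\varepsilon}(y_R)\le2\|H\|^{1/2}+1/R .
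$$
Both sets contain $B^{2n}(\varepsilon)$, so the Euclidean lengths of these paths are bounded. Parametrize the paths with constant speed. A subsequence then converges uniformly, and weakly in $W^{1,2}$, to paths $x,y\in\mathcal P$. They satisfy $x(1)+y(1)=0$ and $A(x)+A(y)=1$.

For compact $X$ the functional $L_X$ is convex and continuous on $W^{1,2}$, hence weakly lower semicontinuous. Therefore
$$
L_D(x)+L_{C\cap\overline{B^{2n}(R_0)}}(y)\le2\|H\|^{1/2}\qquad\forall R_0>0 .
$$
Monotone convergence gives $L_D(x)+L_C(y)\le2\|H\|^{1/2}$, so $\bb(D,C)\le\|H\|$. Together with Proposition~\ref{prop:upper} this proves Theorem~\ref{th:main}.\hfill$\Box$

\section{Proofs of Corollaries~\ref{cor:main}--\ref{cor:BM} and Theorem~\ref{th:cyl}}\label{sec:cor}

\subsection{Proofs of the corollaries}

Corollary~\ref{cor:main} is Theorem~\ref{th:main} with $C=\R^{n,k}$ or $C=\overline D$, combined with Lemma~\ref{lem:b}(ii) and Theorem~\ref{th:JL}.

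For Corollary~\ref{cor:bigon}, Theorem~\ref{th:main} and Lemma~\ref{lem:b}(ii),(iv) give $e(D,C)=\cL({\rm int}(D\times C),\Delta)$. By Theorem~\ref{th:JL}, this is the least positive action of a characteristic arc $(x,u)$ of $D\times C$ with both ends on $\Delta$. For the form $\om\oplus-\om$, condition (\ref{e:arc}) holds for $(x,u)$ exactly when $x$ is a characteristic arc of $D$ and the reverse of $u$ is one of $C$. The end conditions say that these two arcs form a closed curve. Its action is $A(x)-A(u)$, which is the action of $(x,u)$.

For Corollary~\ref{cor:BM}, the left side is infinite if $\overline{C_1+C_2}=\R^{2n}$. Otherwise apply Theorem~\ref{th:main}. The number $2\bb(D,C)^{1/2}$ is the infimum of $L_D(x)+L_C(y)$ over the pairs in (\ref{e:b}) with total action $1$. Since $L_X$ is additive under Minkowski sums, the inequality follows.\hfill$\Box$

\subsection{Proof of Theorem~\ref{th:cyl}}

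\begin{lemma}\label{lem:hyper}
Let $k\le n-2$, and let $D$ be a bounded convex domain containing $0$. Suppose that $x\in\mathcal P$ lies in a hyperplane $Y\supset\R^{n,k}$, and that $x(1)\in V_0^{n,k}$ and $A(x)>0$. Then
$$
c_W(D,\R^{n,k})\le L_D(x)^2/(4A(x)).
$$
\end{lemma}

\begin{proof}
Apply one orthogonal transformation to both $(q_{k+1},\dots,q_n)$ and $(p_{k+1},\dots,p_n)$. This is symplectic and preserves $\R^{n,k}$, so we may assume $Y=\{p_n=0\}$. Let $u\mapsto u'$ be the projection to $\R^{2n-2}$. For $u,v\in Y$ we have $\om(u,v)=\om(u',v')$. Thus $A(x')=A(x)$, $0\le L_{D'}(x')\le L_D(x)$ and $x'(1)\in V_0^{n-1,k}$. Propositions~\ref{prop:fold} and \ref{prop:upper} and Lemma~\ref{lem:b}(i) now give
$$
c_W(D,\R^{n,k})\le e(D',\R^{n-1,k})\le\bb(D',\R^{n-1,k})\le L_D(x)^2/(4A(x)).\qedhere
$$
\end{proof}

To prove (i), translate along $\R^{n,k}$ so that $0\in D$. Let $x^*$ be the given carrier and $x=x^*-x^*(0)$. Then $A(x)=A(x^*)$, and (\ref{e:arc}) gives $L_D(x)=\int\om(x^*,\dot x^*)\,dt=2A(x^*)$. Lemma~\ref{lem:hyper} yields $c_W\le A(x^*)=\cL$. The reverse inequality is (\ref{e:cW}).

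For (ii), Proposition~\ref{prop:fold} and Corollary~\ref{cor:main} give
$$
c_W(D\times B^2(R),\R^{n+1,k})\le e(\overline D,\R^{n,k})=\cL(D,\R^{n,k}).
$$
The reverse inequality follows from (\ref{e:cW}) and Lemma~\ref{lem:b}(ii),(iii).\hfill$\Box$

\section{Proof of Theorem~\ref{th:const}}\label{sec:const}

We first show that a polygon with too few edges to span $\R^{2n}$ already captures a fixed fraction of the maximal action. The unused directions then provide room for folding.

\subsection{Polygons with few edges}

Assume $0\in D$ and write $L=L_D$. Let $V$ be $\{0\}$ or $\R^{n,0}$, and let $d$ be its codimension. Put
$$
\alpha=\sup\{A(x)\mid x\in\mathcal P,\ x(1)\in V,\ L(x)\le1\}.
$$
Let $\alpha_m$ be the same supremum over polygons with at most $m$ edges. By Lemma~\ref{lem:b}, the number $1/(4\alpha)$ equals $\cH(D)$ if $V=\{0\}$, and $\cL(D,\R^{n,0})$ if $V=\R^{n,0}$.

Let $x_1,\dots,x_M\in\mathcal P$ satisfy $\sum x_i(1)\in V$. Concatenate them once in the given order and once in the opposite order. The second sum in (\ref{e:concat}) has opposite signs for the two paths. Hence
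\begin{equation}\label{e:rev}
\sum_iA(x_i)\le\alpha\Big(\sum_iL(x_i)\Big)^2 .
\end{equation}
If the $x_i$ are polygons with at most $m$ edges altogether, then $\alpha$ may be replaced by $\alpha_m$.

\begin{lemma}\label{lem:few}
If $j\ge1$ and $d\le2j+2$, then $\alpha_{2j+1}\ge\frac2{63}\alpha$.
\end{lemma}

\begin{proof}
\step1\textsf{For $m\ge4$ we have $\alpha_{m-1}\ge(1-1/\lfloor m/2\rfloor)\,\alpha_m$.}
Take a polygon $x$ with $m$ edges, $x(1)\in V$ and $L(x)\le1$. Zero edges are allowed. Split it into $\lfloor m/2\rfloor$ pairs of consecutive edges and possibly one further edge. By (\ref{e:rev}), some pair has action at most $\alpha_m/\lfloor m/2\rfloor$. Replace this pair by its chord. This does not increase $L$, and by (\ref{e:concat}) it subtracts the action of the pair from $A(x)$. Taking the supremum over $x$ proves the claim.

\step2\textsf{For $M\ge1$ we have $\alpha_M\ge(1-(d+1)/M)\,\alpha$.}
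Take $x\in\mathcal P$ with $x(1)\in V$ and $L(x)\le1$, and fix $\delta>(d+1)\alpha/M^2$. Set $t_0=0$. For as long as possible, let $t_i$ be the first time after $t_{i-1}$ at which the piece $x_i=x|_{[t_{i-1},t_i]}-x(t_{i-1})$ has action $\delta$. Each piece is reparametrized on $[0,1]$.

We claim that $t_M$ does not exist. Suppose that it does, and let $x_{M+1}$ be the segment from $0$ to $x(1)-x(t_M)$. The polyhedron
$$
\Big\{\mu\in[0,\infty)^{M+1}\ \Big|\ \sum\mu_ix_i(1)\in V,\ \ \sum\mu_iL(x_i)\le1\Big\}
$$
contains $(1,\dots,1)$. The function $\mu_1+\dots+\mu_M$ is bounded on it, because $L(x_i)>0$ for $i\le M$. So it has a maximum, which is at least $M$ and is attained at a vertex $\mu$.

Apart from the sign conditions there are only $d+1$ constraints. Hence $\mu$ has at most $d+1$ nonzero coordinates. The Cauchy-Schwarz inequality and (\ref{e:rev}), applied to the paths $\mu_ix_i$, give
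$$
\frac{\delta M^2}{d+1}\le\delta\sum_{i\le M}\mu_i^2\le\alpha .
$$
This contradicts the choice of $\delta$.

Thus $x$ splits into at most $M$ pieces, each of action at most $\delta$. Their chords form a polygon with length at most $1$ and action at least $A(x)-M\delta$. Let $\delta$ decrease to $(d+1)\alpha/M^2$ and take the supremum over $x$.

\step3\textsf{Conclusion.}
Apply Step 1 for $m=2j+2,\dots,4j+3$, and Step 2 with $M=4j+3$. We get
$$
\alpha_{2j+1}\ge\prod_{i=j+1}^{2j+1}\Big(1-\frac1i\Big)^2\alpha_{4j+3}
\ge\Big(\frac j{2j+1}\Big)^2\frac{2j}{4j+3}\,\alpha\ge\frac19\cdot\frac27\,\alpha .\qedhere
$$
\end{proof}

\subsection{Multiple folding}

\begin{lemma}\label{lem:spiral}
Let $X\subset\R^{2m}$ be compact and convex, and let $Q\subset\R^2$ be bounded. If $a>\bb(X,X)$, then $X\times Q$ embeds symplectically in $\R^{2m}\times B^2(r)$, where $\pi r^2=2a$.
\end{lemma}

\begin{proof}
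Translate $X$ into the half-space $U=\{p_1\le0\}$. Taking a loop for $x$ and $y=0$ in (\ref{e:b}) shows that $\bb(X,U)\le\bb(X,X)$. By Proposition~\ref{prop:upper} there are a compactly supported $H$ and $\delta>0$ such that $\|H\|<a$ and $\phi_H^1(X)\subset\{p_1\ge\delta\}$.

Fix $0<\eta<2a-2\|H\|$. After an affine area-preserving map, $Q\subset(0,M)\times(0,\eta)$ for some integer $M$.

\step1\textsf{A shift of small energy.}
Choose a vector $u$ along the $q_1$-axis so long that the translates of $X\cup\bigcup_t{\rm supp}\,H_t$ by $0,u,\dots,Mu$ are pairwise disjoint. The sum of the corresponding translates of $H$ has the same oscillation as $H$. Let $\Psi$ be its time-one map.

Let $\beta(z)=z+\chi(p_1)u$, where $\chi$ is smooth, equals $0$ on $(-\infty,0]$ and equals $1$ on $[\delta,\infty)$. This is a symplectomorphism. The commutator $\phi=\Psi^{-1}\beta\Psi\beta^{-1}$ satisfies
$$
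\phi(X+iu)=\Psi^{-1}\big(\phi_H^1(X)+(i+1)u\big)=X+(i+1)u\qquad(0\le i<M).
$$
It is the product of $\Psi^{-1}$ and a conjugate of $\Psi$. So it is the time-one map of a compactly supported Hamiltonian $G$ with $\|G\|=2\|H\|$, which we may take $1$-periodic in time.

\step2\textsf{Winding.}
Consider the map
$$
(z,t,s)\longmapsto\big(\phi_G^t(z),\ t\bmod1,\ s+G_t(\phi_G^t(z))\big).
$$
It preserves $\om+dt\wedge ds$, because the pullback of $\om$ by $(z,t)\mapsto\phi_G^t(z)$ is $\om-dt\wedge d(G_t\circ\phi_G^t)$.

Suppose that two points $(z,t,s)$ and $(z',t+i,s')$ of $X\times(0,M)\times(0,\eta)$, with $i\ge0$, have the same image. Then $i<M$ is an integer and $z=\phi^i(z')\in X\cap(X+iu)$. Hence $i=0$, and the two points coincide. So the map is an embedding of this set.

Since $\|G\|+\eta<2a$, there are smooth $1$-periodic functions $g_-(t)<\min G_t$ and $g_+(t)>\max G_t+\eta$ with $\int_0^1(g_+-g_-)\,dt<2a$. The image lies over the annulus $\{g_-(t)<s<g_+(t)\}$. This annulus has area less than $2a$, so it embeds symplectically in $B^2(r)$.
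\end{proof}

\subsection{Completion of the proof}

(i) Assume $0\in D$ and let $a>\frac{63}2\cH(D)$. Apply Lemma~\ref{lem:few} with $V=\{0\}$, $d=2n$ and $j=n-1$. It gives a closed polygon $x$ with $2n-1$ edges, $A(x)>0$ and $L_D(x)^2/(4A(x))<a$.

After a small perturbation which keeps $x$ closed, its first $2n-2$ edges span a symplectic subspace $E$ of dimension $2n-2$. Then $x$ lies in $E$. Let $X$ and $Q$ be the projections of $\overline D$ to the summands of $\R^{2n}=E\oplus E^{\om}$. On $E$ we have $\sigma_X=\sigma_D$, so $\bb(X,X)<a$. Since $D\subset X\times Q$, Lemma~\ref{lem:spiral} gives $c_Z(D)\le2a$.

(ii) Translate along $\R^{n,0}$ so that $0\in D$, and let $a>\frac{63}2\cL(D,\R^{n,0})$. Apply Lemma~\ref{lem:few} with $V=\R^{n,0}$, $d=n$ and $j=\lfloor(n-1)/2\rfloor\ge1$. It gives a polygon $x$ from $0$ to $\R^{n,0}$ with at most $n$ edges, $A(x)>0$ and $L_D(x)^2/(4A(x))<a$.

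At most $n-1$ vertices of $x$ lie outside $\R^{n,0}$. Hence $x$ lies in a hyperplane containing $\R^{n,0}$, and Lemma~\ref{lem:hyper} gives $c_W(D,\R^{n,0})<a$.\hfill$\Box$

\section{A conjecture on the cylindrical capacities}\label{sec:conj}

Theorem~\ref{th:main} determines the disjunction energy exactly. For embeddings, the optimal statement would be the following.

\begin{guess}
For every bounded convex domain $D\subset\R^{2n}$ we have $c_Z(D)=\cH(D)$. If $D$ meets $\R^{n,k}$, then $c_W(D,\R^{n,k})=\cL(D,\R^{n,k})$.
\end{guess}

The first equality is known for $n\le2$ by \cite{AEK}. We have neither proved nor disproved the conjecture in general. Theorem~\ref{th:cyl} gives the second equality after one stabilization. Theorem~\ref{th:const} gives the first equality, and the Lagrangian case of the second for $n\ge3$, up to absolute constants.

The conjecture is not a formal consequence of Corollary~\ref{cor:main}. Hamenst\"adt \cite{Ha} constructed a star-shaped domain in $\R^4$ whose cylindrical capacity exceeds its proper displacement energy. In our argument the obstacle is the conjugation in Lemma~\ref{lem:shear}, which preserves the Hofer norm of an isotopy but moves its support.

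\end{document}
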